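\documentclass[11pt]{amsart}
\usepackage{amssymb}

\renewcommand{\H}{\mathbb{H}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\DeclareMathOperator{\Isom}{Isom}
\DeclareMathOperator{\dist}{dist}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem*{thm:main}{Theorem \ref{thm:main}}
\numberwithin{equation}{section}

\begin{document}

\title[Singularity of boundary maps]{Singularity of boundary maps for non-faithful Kleinian representations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $M$ be a closed Riemannian $d$-manifold, and let $\rho$ be a representation of $\pi_1(M)$ onto a discrete, Zariski dense group of isometries of $\H^n$ with $n>d$. We do not assume that $\rho$ is faithful or that its image is geometrically finite. We show that the harmonic measure induced on $S^{n-1}$ by Brownian motion on $M$ is singular to the Lebesgue measure. It is also singular to every conformal measure of dimension $\delta$, unless $n=d+1$ and $d/2-\delta$ is a positive integer. Scalar flat conformally flat manifolds show that an exception is necessary. As a consequence, the singularity theorem of Sullivan and Tukia holds in this range without any injectivity assumption on the boundary map.
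\end{abstract}
\maketitle

\section{Introduction}

A non-elementary representation of a hyperbolic lattice into $\Isom(\H^n)$ has a measurable equivariant boundary map, and a basic problem is to decide when this map respects the natural measure classes at infinity. Sullivan \cite{Sul82} and Tukia \cite{Tuk} solved the problem for maps which are injective outside a null set: such a map is either M\"obius or totally singular. Singularity results for Cannon-Thurston maps and for other measure classes were obtained more recently by Gadre, Maher, Pfaff and Uyanik \cite{GMPU} and by Kim and Zimmer \cite{KZ}.

When the representation has infinite kernel, the boundary map is constant on the orbits of the kernel, and the comparison of cross ratios used by Sullivan and Tukia is no longer available. Their dichotomy is in fact false in this generality. A holomorphic branched covering between closed hyperbolic surfaces lifts to an inner function, whose boundary values preserve the Lebesgue class. This leaves the question whether a boundary map can also preserve the Lebesgue class while raising the dimension of the sphere, as the classical Peano curves do. To our knowledge this was open even for epimorphisms from surface groups to closed hyperbolic $3$-manifold groups.

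The question makes sense for any closed Riemannian manifold $M$. Let $\rho:\pi_1(M)\to\Isom(\H^n)$ have discrete non-elementary image. An equivariant map sends almost every Brownian path in the universal cover to a path converging to a point of $S^{n-1}$. We call the distribution $\nu$ of this point the {\it harmonic measure} of $\rho$. If $M$ is hyperbolic, then $\nu$ is the image of the Lebesgue measure under the boundary map.

In this form, the problem is the continuous counterpart of the singularity conjecture of Kaimanovich and Le Prince \cite{KL} for finitely supported random walks. That conjecture was recently proved for cocompact Fuchsian groups by Kosenko and Tiozzo \cite{KT}, and for classes of lattices in higher dimensions, including the cocompact ones in dimension three, by Bogachev \cite{Bog}. These results do not apply to Brownian motion. Its discretisation by Lyons and Sullivan \cite{LS} has infinite support, and for the identity representation of a lattice it does produce the Lebesgue class. We shall show that the dimension of $M$ is an obstruction.

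\begin{thm}\label{thm:main}
Let $M$ be a closed connected Riemannian manifold of dimension $d\ge2$. Let $\rho:\pi_1(M)\to\Isom(\H^n)$ be a representation whose image $\Gamma$ is discrete and Zariski dense, and let $\nu$ be its harmonic measure. If $n>d$, then the following hold.
\begin{enumerate}
\item The measure $\nu$ is singular to the Lebesgue measure of $S^{n-1}$.
\item The measure $\nu$ is singular to every $\Gamma$-conformal measure of dimension $\delta$, unless $n=d+1$ and $d/2-\delta$ is a positive integer.
\end{enumerate}
\end{thm}

This answers the question above in the negative for cocompact lattices and discrete images.

\begin{cor}\label{cor}
Let $\pi$ be a cocompact lattice in $\Isom(\H^d)$, and let $\rho:\pi\to\Isom(\H^n)$, with $n>d\ge2$, have discrete and Zariski dense image. Let $k:S^{d-1}\to S^{n-1}$ be measurable and equivariant almost everywhere. Let $\sigma$ be the Lebesgue measure, or any $\rho(\pi)$-conformal measure not excepted in Theorem \ref{thm:main}. Then $k$ maps a set of full Lebesgue measure into a $\sigma$-null set.
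\end{cor}

The assumption $n>d$ is sharp, as is seen from closed hyperbolic $n$-manifolds and their products with tori. Since $\delta$ is positive, there is no exception in (2) for surfaces. For every $d\ge3$ the exceptional value $\delta=d/2-1$ really occurs (Proposition \ref{example}). Thus the list of exceptions is exact for $d\le4$. We do not know whether the smaller exceptional values occur when $d\ge5$, and we do not classify the non-singular examples with $n\le d$.

The proof starts from the observation of Sullivan and Tukia that ergodicity on pairs of boundary points identifies two invariant measures. If $\nu$ is equivalent to a conformal measure, it shows that the Na\"im kernel of the covering associated with $\ker\rho$ is $|\xi-\eta|^{-2\delta}$. As in \cite{KT,Bog}, we then play this explicit kernel against a factorisation through the Green function. Those papers factor through a separating subset of the group. We instead count, along a closed geodesic, the modes which decay with exponential rate at most $k$. The kernel $|\xi-\eta|^{-2\delta}$ has about $k^{n-1}$ of them, apart from the exceptional values of $\delta$. A determinant estimate shows that the Green operator has at most $k^{p-1}\log k$ of them, up to a constant, whenever $p$ exceeds both $d$ and the critical exponent of $\Gamma$.

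\section{Preliminaries}

\subsection{Conformal measures}\label{conf}
Unless otherwise stated we use the ball model of $\H^n$, with centre $o$. We write $d_\H$ for the hyperbolic distance, and $|z-z'|$ or $\dist$ for the Euclidean distance in the closed ball. A subgroup of $\Isom(\H^n)$ is {\it Zariski dense} if its Zariski closure contains the identity component.

Let $\Gamma$ be discrete and Zariski dense. It contains a non-abelian free group and loxodromic elements. Its limit set $\Lambda_\Gamma$ is the unique minimal non-empty closed invariant subset of $S^{n-1}$. We shall use the {\it convergence property}: if $\gamma_io\to\xi\in S^{n-1}$, then a subsequence of $\gamma_i$ converges to $\xi$ locally uniformly outside one point of $\Lambda_\Gamma$.

The critical exponent $\delta_\Gamma$ is the abscissa of convergence of $\sum_\gamma e^{-p\,d_\H(o,\gamma o)}$. A {\it conformal measure} of dimension $\delta$ is a non-zero finite Borel measure $\sigma$ on $S^{n-1}$ with $\sigma(\gamma A)=\int_A|\gamma'|^\delta d\sigma$ for all $\gamma\in\Gamma$ and all Borel sets $A$. The Lebesgue measure is conformal of dimension $n-1$. By \cite{Sul79} we have
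\begin{equation}\label{delta}
0<\delta_\Gamma\le\min\{\delta,\ n-1\},
\end{equation}
and the measure $|\xi-\eta|^{-2\delta}d\sigma(\xi)d\sigma(\eta)$ on pairs of distinct points is $\Gamma$-invariant.

\begin{lem}\label{zariski}
If an open set $U\subset S^{n-1}$ meets $\Lambda_\Gamma$, then $U\cap\Lambda_\Gamma$ is not contained in a proper real algebraic subset of $S^{n-1}$.
\end{lem}
\begin{proof}
Finitely many translates of $U$ cover $\Lambda_\Gamma$. If the lemma were false, the Zariski closure of $\Lambda_\Gamma$ would therefore be a proper subset of the sphere. But it is invariant under the Zariski closure of $\Gamma$, which acts transitively.
\end{proof}

\subsection{The covering and its Green operator}
Let $M$, $\rho$ and $\Gamma$ be as in Theorem \ref{thm:main}. The inequality $n>d$ will not be used before Section \ref{sing}. Let $X$ be the covering of $M$ associated with $\ker\rho$, so that $M=X/\Gamma$. We fix a smooth equivariant map $F:X\to\H^n$, which exists because $\H^n$ is contractible. It is proper, and its first and second covariant derivatives are bounded. The letters $c$ and $C$ denote positive constants which may change from line to line.

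Set $r(x)=d_\H(o,F(x))$. By the compactness of $M$,
\begin{equation}\label{int}
\int_Xe^{-pr}<\infty\qquad\text{for }p>\delta_\Gamma .
\end{equation}
Taking $p=n$, we see that a $1$-separated subset of $\{r\le R\}$ has at most $Ce^{nR}$ points.

Since $\Gamma$ is non-amenable, the bottom $\lambda$ of the spectrum of $-\Delta$ on $L^2(X)$ is positive, by Brooks \cite{Br}. We denote the Green operator $(-\Delta)^{-1}=\int_0^\infty e^{t\Delta}dt$ by $G$, and apply it to measures by means of its symmetric kernel. As $X$ has bounded geometry, its heat kernel satisfies
\begin{equation}\label{heat}
p_t(x,y)\le Ct^{-d/2}\quad(t\le1),\qquad p_t(x,x)\le Ce^{-\lambda t}\quad(t\ge1).
\end{equation}
Let $q=\max\{2n,d\}$. By interpolation, the norm of $e^{t\Delta}:L^q\to L^\infty$ is at most $Ct^{-d/(2q)}$ for $t\le1$, and at most $Ce^{-2\lambda t/q}$ for $t\ge1$. Hence $G$ is bounded from $L^q$ to $L^\infty$. Since $e^{-r/2}\in L^q$ by \eqref{int}, we get
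\begin{equation}\label{pot}
\|G(e^{-r}1_{\{r\ge R\}})\|_\infty\le Ce^{-R/2}\qquad(R\ge0).
\end{equation}

\subsection{Harmonic measures}
Let $W_t$ be the Brownian motion on $X$ with generator $\Delta$. It is defined for all times, and it is transient because $\lambda>0$. The estimate in the next lemma is modelled on Gou\"ezel's estimate for paths avoiding a ball in a hyperbolic group \cite{Gou}.

\begin{lem}\label{escape}
Almost surely $F(W_t)$ converges to a point $Z\in S^{n-1}$. Moreover, for all $x\in X$, $R\ge0$ and $\epsilon>0$,
$$\P_x\big(r(W_t)\ge R\text{ for all }t,\ \ |Z-F(x)|\ge\epsilon\big)\le C\exp(-c\epsilon e^{R/2}).$$
\end{lem}
\begin{proof}
Let $w$ be a Euclidean coordinate of $F$, or its negative. The hyperbolic gradient and Hessian of a coordinate function at $z$ have norm $O(1-|z|^2)$. Hence $|\nabla w|$ and $|\Delta w|$ are at most $Ce^{-r}$. By \eqref{pot}, both the total drift and the quadratic variation of $w(W_t)$ have finite expectation, so $w(W_t)$ converges. The limit $Z$ lies on the sphere since $W_t$ is transient and $F$ is proper.

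Put $\tau=c_0e^{R/2}$ with $0<c_0\le1$. On $\{r\ge R\}$ the function $\tau\Delta w+\tau^2|\nabla w|^2$ is bounded by $V=C\tau e^{-r}1_{\{r\ge R\}}$. By \eqref{pot} we can fix $c_0$, independently of $R$, so that $\|GV\|_\infty\le1/2$. Expanding the exponential and using the Markov property (Khas'minskii's lemma), we get $\E_x\exp\int_0^\infty V(W_t)dt\le2$. The process
$$Y_t=\exp\Big(\tau w(W_t)-\tau w(x)-\int_0^t(\tau\Delta w+\tau^2|\nabla w|^2)(W_{t'})\,dt'\Big)$$
is a positive local martingale, so $\E_xY_\infty\le1$. Let $w_\infty=\lim w(W_t)$, and let $\mathcal E$ be the event that the path stays in $\{r\ge R\}$. On $\mathcal E$ we have $e^{\tau(w_\infty-w(x))}\le Y_\infty\exp\int_0^\infty V(W_t)dt$. The Cauchy-Schwarz inequality gives
$$\E_x\big[1_{\mathcal E}\,e^{\tau(w_\infty-w(x))/2}\big]\le\sqrt2 .$$
If $|Z-F(x)|\ge\epsilon$, then $w_\infty-w(x)\ge\epsilon/\sqrt n$ for one of the $2n$ choices of $w$. Markov's inequality completes the proof.
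\end{proof}

Let $\nu_x$ be the distribution of $Z$ under $\P_x$. It does not depend on $F$, since two equivariant maps are at bounded distance. For a bounded Borel function $f$ on $S^{n-1}$, the function $u_f(x)=\int f\,d\nu_x$ is harmonic. By the maximum principle the measures $\nu_x$ are equivalent to each other, and $\nu$ denotes any one of them. It is quasi-invariant because $\gamma_*\nu_x=\nu_{\gamma x}$. The following is a standard property of harmonic measures (compare \cite{Kai03}).

\begin{lem}\label{ergodic}
The diagonal action of $\Gamma$ is ergodic for $\nu\times\nu$. In particular $\nu$ is ergodic and has no atom.
\end{lem}
\begin{proof}
Consider the two-sided stationary Brownian motion on $M$, whose time shift is ergodic. A path lifts to $X$ uniquely up to $\Gamma$, and the lift has two limits $Z_-$ and $Z_+$. By reversibility, their joint distribution given $W_0=x$ is $\nu_x\times\nu_x$. If $A$ is an invariant Borel set of pairs, then the event $(Z_-,Z_+)\in A$ is independent of the lift and is shift invariant. Hence $A$ is null or conull. The diagonal cannot be conull, because $\Gamma$ has no fixed point.
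\end{proof}

\section{The Na\"im measure}

The Na\"im kernel \cite{Naim} defines an invariant measure on pairs of boundary points; see \cite{Kai90} for negatively curved manifolds. Our covering $X$ need not be Gromov hyperbolic, so we construct this measure directly, together with the approximation that we need. For a closed set $A\subset S^{n-1}$, put
$$U(A,\epsilon)=\{x\in X\mid\dist(F(x),A)<\epsilon\}.$$
We write $O(\epsilon^\infty)$ for a quantity which is $O(\epsilon^b)$ for every $b$.

\begin{prop}\label{factor}
There is a non-zero $\Gamma$-invariant measure $\Theta=\theta\cdot(\nu\times\nu)$, with $0\le\theta\le\infty$, which has the following property. Let $\epsilon>0$ be sufficiently small, and let $A,B\subset S^{n-1}$ be closed sets with $\dist(A,B)\ge5\epsilon$. Then $\Theta(A\times B)<\infty$. Moreover, to Borel functions $f$ and $g$ with $|f|\le1_A$ and $|g|\le1_B$ we can assign $\varphi_f,\psi_g\in L^2(X)$, vanishing outside $U(A,2\epsilon)$ and $U(B,2\epsilon)$ respectively, so that
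$$\|\varphi_f\|_2,\ \|\psi_g\|_2\le C\epsilon^{-4n},\qquad\Theta(f\otimes g)=\langle G\varphi_f,\psi_g\rangle+O(\epsilon^\infty).$$
The constants are independent of $A,B,f$ and $g$.
\end{prop}

Let $K\subset X$ be a non-empty compact domain with smooth boundary. For a bounded Borel function $f$ on the sphere, set
$$u_f^K(x)=\E_x[f(Z);\ W_t\notin K\text{ for all }t].$$
This function is continuous, vanishes on $K$, and is harmonic outside $K$ and smooth there up to $\partial K$. Hence $e_f^K=\Delta u_f^K$ is a signed measure on $\partial K$, whose density is the outer normal derivative of $u^K_f$. It depends linearly on $f$ and is non-negative when $f$ is. The difference $u_f-u_f^K$ is dominated by a multiple of the hitting probability of $K$, which is a potential by transience. The Riesz decomposition therefore gives
\begin{equation}\label{riesz}
u_f-u_f^K=Ge_f^K .
\end{equation}
In particular $Ge_f^K=u_f$ on $K$, and $Ge_1^K\le1$ everywhere. We define
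\begin{equation}\label{thetaK}
\Theta_K(f\otimes g)=\int u_g\,de_f^K=\int Ge_g^K\,de_f^K .
\end{equation}

\begin{lem}\label{monotone}
Formula \eqref{thetaK} defines a non-zero finite measure $\Theta_K\ll\nu\times\nu$. If $K\subset K'$, then $\Theta_K\le\Theta_{K'}$ and
$$(\Theta_{K'}-\Theta_K)(f\otimes g)=\int u_g^K\,de_f^{K'}.$$
\end{lem}
\begin{proof}
For $x\in\partial K$, let $\kappa_x(f)$ be the outer normal derivative of $u_f^K$ at $x$. If $f_i$ decreases to $0$ almost everywhere with respect to $\nu$, then $0\le u^K_{f_i}\le u_{f_i}\to0$ locally uniformly. The boundary gradient estimate shows that $\kappa_x(f_i)\to0$. Thus $\kappa_x$ is a finite measure with $\kappa_x\ll\nu$, and $\Theta_K=\int_{\partial K}\kappa_x\times\nu_x\,dS(x)$. This is non-zero since $Ge_1^K=1$ on $K$.

By \eqref{riesz} and the symmetry of $G$,
$$\int(u_g-u_g^K)\,de_f^{K'}=\int Ge_f^{K'}de_g^K=\int u_f\,de_g^K=\Theta_K(f\otimes g).$$
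This proves the formula. Its right hand side is again an integral of products of non-negative measures.
\end{proof}

We let $\Theta$ be the increasing limit of the measures $\Theta_K$ as $K$ exhausts $X$. It is independent of the exhaustion, and it is invariant because $\gamma_*\Theta_K=\Theta_{\gamma K}$. For each large integer $R$ we choose a domain $K_R$ as above with $\{r\le R\}\subset K_R\subset\{r\le R+1\}$. We write $u_A^R$ and $e_A^R$ for $u_f^K$ and $e_f^K$ when $f=1_A$ and $K=K_R$.

\begin{lem}\label{local}
The total mass of $e_A^R$ is at most $Ce^{nR}$. Its mass outside $U(A,\epsilon)$ is at most $Ce^{nR}\exp(-c\epsilon e^{R/2})$.
\end{lem}
\begin{proof}
For $x\in\partial K_R$, take a function $\chi\ge0$ which equals $1$ on the ball $D(x,1)$ of $X$, is supported in $D(x,2)$, and satisfies $|\Delta\chi|\le C$. Then
$$e_A^R(D(x,1))\le\int u_A^R\,\Delta\chi\le C\sup_{D(x,2)}u_A^R\le C.$$
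The Euclidean diameter of $F(D(x,2))$ is at most $Ce^{-R}$. If $x\notin U(A,\epsilon)$, Lemma \ref{escape} therefore bounds the supremum by $C\exp(-c\epsilon e^{R/2})$. We now sum over a maximal $1$-separated subset of $\partial K_R$, or of $\partial K_R\setminus U(A,\epsilon)$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{factor}]
Let $R=\lceil4\log(1/\epsilon)\rceil$. For $i\ge R$, Lemma \ref{monotone} gives
$$(\Theta_{K_{i+1}}-\Theta_{K_i})(A\times B)=\int u_B^i\,de_A^{i+1}.$$
On $U(A,\epsilon)$ we bound the integrand by Lemma \ref{escape}, and elsewhere we bound the measure by Lemma \ref{local}. Since $\epsilon e^{i/2}\ge e^{i/4}$, the integral is at most $Ce^{ni}\exp(-ce^{i/4})$. Summing over $i$, we obtain $(\Theta-\Theta_{K_R})(A\times B)=O(\epsilon^\infty)$. In particular $\Theta(A\times B)$ is finite.

Let $\mu_f$ be the restriction of $e_f^{K_R}$ to $U(A,\epsilon)$, and let $\mu_g$ be that of $e_g^{K_R}$ to $U(B,\epsilon)$. By Lemma \ref{local}, their total variations are at most $C\epsilon^{-4n}$, and the discarded parts have total variation $O(\epsilon^\infty)$. All these measures are dominated by $e_1^{K_R}$, so their potentials are bounded by $1$. Thus \eqref{thetaK} gives
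$$\Theta(f\otimes g)=\int G\mu_g\,d\mu_f+O(\epsilon^\infty).$$

Let $V_A$ be the open $1$-neighbourhood of $\partial K_R\cap U(A,\epsilon)$, and define $V_B$ likewise. Since $e^{-R}\le\epsilon^4$, for small $\epsilon$ they lie in $U(A,2\epsilon)$ and $U(B,2\epsilon)$ and have disjoint compact closures. A harmonic function $u$ on $D(x,1)$ satisfies $|u(x)|\le C\|u\|_{L^2(D(x,1))}$. Hence there is $\varphi_f\in L^2(V_A)$, of norm at most $C\epsilon^{-4n}$, such that $\int u\,d\mu_f=\int u\varphi_f$ for every harmonic $u\in L^2(V_A)$. We define $\psi_g$ in the same way and extend both functions by zero. Since $G\mu_g$ is harmonic on $V_A$ and $G\varphi_f$ is harmonic on $V_B$,
$$\int G\mu_g\,d\mu_f=\int\varphi_f\,G\mu_g=\int G\varphi_f\,d\mu_g=\langle G\varphi_f,\psi_g\rangle .$$
This completes the proof.
\end{proof}

\section{The weighted Green operator}

For a bounded operator $T$, let $a_N(T)$ be the distance in norm from $T$ to the operators of rank less than $N$. For an $N\times N$ matrix this is the smallest singular value.

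\begin{prop}\label{weyl}
Let $p>d$ and $\kappa>0$. There is a constant $C$ such that for every bounded $\kappa$-Lipschitz function $h:X\to\R$, every $\tau\ge2$ and every $N\ge1$,
$$a_N(e^{\tau h}Ge^{-\tau h})\le\frac2\lambda\exp\Big(\frac{C\tau^p\log\tau}{N}\int_X|\nabla h|^p\Big).$$
\end{prop}

Conjugation by exponential weights goes back to Combes and Thomas \cite{CT}. We use large weights, and control the resulting loss by a determinant, as is done for resolvents in scattering theory (see \cite{DZ}).

We may assume that $\nabla h\in L^p$. Let $\mathcal H$ be the complex Sobolev space $W^{1,2}(X)$ with the norm $\|\nabla u\|_2$, which is complete since $\lambda>0$. Then $\nabla$ is an isometry from $\mathcal H$ into the space of square integrable vector fields. We define a second operator between these spaces by $Yu=u\nabla h$. Its norm is at most $\kappa\lambda^{-1/2}$.

\begin{lem}\label{schatten}
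We have $\sum_Na_N(Y)^p\le C\int_X|\nabla h|^p$.
\end{lem}
\begin{proof}
Put $b=|\nabla h|$. The operator $Y$ has the same singular values as $bG^{1/2}$ on $L^2(X)$. The kernel of $G^{p/2}$ on the diagonal is a constant multiple of $\int_0^\infty t^{p/2-1}p_t(x,x)dt$, which is bounded by \eqref{heat} since $p>d$. Hence the squared Hilbert-Schmidt norm of $b^{p/2}G^{p/4}$ is at most $C\int b^p$. The family $b^{pz/2}G^{pz/4}$ satisfies this bound for $\operatorname{Re}z=1$, and has norm at most $1$ for $\operatorname{Re}z=0$. Complex interpolation of Schatten norms \cite[Chapter 2]{Sim} at $z=2/p$ gives the lemma.
\end{proof}

\begin{proof}[Proof of Proposition \ref{weyl}]
Consider the polynomial family
$$T(z)=(\nabla^*+zY^*)(\nabla-zY)$$
of operators on $\mathcal H$. Multiplication by $e^{zh}$ is a bounded invertible operator $m_z$ on $\mathcal H$, and
$$\langle T(z)u,v\rangle_{\mathcal H}=\int\nabla(e^{-zh}u)\cdot\nabla(e^{zh}\bar v).$$
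Thus $T(z)=m_{\bar z}^*m_{-z}$ is invertible for every $z$, and $T(0)=1$. The inclusion $\iota:\mathcal H\to L^2(X)$ satisfies $\iota\iota^*=G$ and $\|\iota\|^2=1/\lambda$. Therefore
\begin{equation}\label{inverse}
e^{\tau h}Ge^{-\tau h}=\iota\,T(\tau)^{-1}\iota^* .
\end{equation}

By Lemma \ref{schatten} we can write $Y=Y_1+Y_2$, where $\|Y_2\|\le1/(10\tau)$ and $Y_1$ has rank
$$J\le C\tau^p\int_X|\nabla h|^p .$$
Define $T_2(z)$ like $T(z)$, with $Y_2$ in place of $Y$. For $|z|\le2\tau$ we have $\|T_2(z)-1\|<1/2$, and
$$T(z)-T_2(z)=zY_1^*(\nabla-zY)-z(\nabla^*+zY_2^*)Y_1$$
has rank at most $2J$. Hence $S(z)=T_2(z)^{-1}T(z)$ is invertible and differs from the identity by an operator of rank at most $2J$. Its norm is at most $E=2(1+2\tau\kappa\lambda^{-1/2})^2$.

The function $\Phi(z)=\det S(z)$ is holomorphic and has no zero in this disc. It satisfies $\Phi(0)=1$ and $|\Phi|\le E^{2J}$. Harnack's inequality for the non-negative harmonic function $2J\log E-\log|\Phi|$ gives
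$$|\Phi(\tau)|\ge E^{-4J}.$$

The ranges of $S(\tau)-1$ and of its adjoint span a subspace of dimension at most $4J$. This subspace is preserved by $S(\tau)$, which is the identity on the orthogonal complement. The singular values of $S(\tau)$ on the subspace are at most $E$, and their product is $|\Phi(\tau)|$. If $a=a_N(S(\tau)^{-1})>1$, then $N$ of them are at most $1/a$, so that $E^{-4J}\le a^{-N}E^{4J}$. In every case we get $a\le E^{8J/N}$. Since $T(\tau)^{-1}=S(\tau)^{-1}T_2(\tau)^{-1}$ and $\log E\le C\log\tau$, the proposition follows from \eqref{inverse}.
\end{proof}

\section{Singularity}\label{sing}

We now combine the two propositions.

\begin{thm:main}
Let $M$ be a closed connected Riemannian manifold of dimension $d\ge2$. Let $\rho:\pi_1(M)\to\Isom(\H^n)$ be a representation whose image $\Gamma$ is discrete and Zariski dense, and let $\nu$ be its harmonic measure. If $n>d$, then the following hold.
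\begin{enumerate}
\item The measure $\nu$ is singular to the Lebesgue measure of $S^{n-1}$.
\item The measure $\nu$ is singular to every $\Gamma$-conformal measure of dimension $\delta$, unless $n=d+1$ and $d/2-\delta$ is a positive integer.
\end{enumerate}
\end{thm:main}

Statement (1) is a special case of (2), with $\delta=n-1>d/2$. Suppose that $\nu$ is not singular to a conformal measure $\sigma$ of dimension $\delta$.

\begin{lem}\label{identify}
After replacing $\sigma$ by a conformal measure of the same dimension, we have $d\Theta=c|\xi-\eta|^{-2\delta}d\sigma(\xi)d\sigma(\eta)$ with $0<c<\infty$.
\end{lem}
\begin{proof}
Both $\nu$ and $\sigma$ are quasi-invariant, and $\nu$ is ergodic. The Lebesgue decomposition therefore shows that $\nu\ll\sigma$. The set where $d\nu/d\sigma>0$ is invariant up to $\sigma$-null sets, so the restriction of $\sigma$ to this set is conformal and equivalent to $\nu$. With this choice, the density of $\Theta$ with respect to $|\xi-\eta|^{-2\delta}d\sigma\,d\sigma$ is invariant. By Lemma \ref{ergodic} it is a constant, which is positive and finite by Proposition \ref{factor}.
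\end{proof}

Put $m=n-1\ge2$. We choose a loxodromic element $\gamma\in\Gamma$. Conjugating $\Gamma$ at the outset, we may assume that its axis passes through $o$. We use upper half space coordinates in which $o=(0,\dots,0,1)$ and $\gamma(z)=e^{-\ell}Qz$, where $\ell>0$ and $Q\in O(m)$. We multiply $\sigma$ by the $\delta$-th power of the derivative of this change of coordinates. It then becomes a locally finite measure on $\R^m$, conformal for the Euclidean metric, and Lemma \ref{identify} keeps its form. For an integer $j\ge1$ we set $s=e^{-j\ell}$ and
$$A_j=\{x\in\R^m\mid|x|\le s\},\qquad B=\{y\in\R^m\mid2\le|y|\le3e^\ell\}.$$
Finally, let $m'=m-1$ if $m/2-\delta$ is a positive integer, and $m'=m$ otherwise.

\begin{lem}\label{lower}
There is $c_1>0$ with the following property. For every integer $k\ge1$ there are $N\ge c_1k^{m'}$ and $c_k>0$ such that, for all large $j$, we can find Borel functions $|f_\alpha|\le1_{A_j}$ and $|g_\beta|\le1_B$, where $1\le\alpha,\beta\le N$, whose matrix $\mathsf M_j=(\Theta(f_\alpha\otimes g_\beta))$ satisfies
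$$a_N(\mathsf M_j)\ge c_ks^{k+\delta}.$$
\end{lem}
\begin{proof}
Let $Z_i(x,z)$ be the reproducing kernel of the space of harmonic homogeneous polynomials of degree $i$ on $\R^m$, for the normalised measure on the unit sphere. The generating function and the connection formula for Gegenbauer polynomials \cite[18.12.4, 18.18.16]{DLMF} give
\begin{equation}\label{gegen}
(1-2x\cdot z+|x|^2|z|^2)^{-\delta}=\sum_{i,l\ge0}\frac{(\delta)_{i+l}\,(\delta+1-\frac m2)_l}{(\frac m2)_{i+l}\ l!}\,|x|^{2l}|z|^{2l}Z_i(x,z)
\end{equation}
for $|x||z|<1$, where $(a)_l=a(a+1)\cdots(a+l-1)$. For $m=2$ this is the product of two binomial series.

We list as $P_1,\dots,P_N$ the polynomials $|x|^{2l}H(x)$, where $H$ runs over a real orthonormal basis of the harmonic polynomials of degree $i$, and $(i,l)$ runs over the pairs with $i+2l\le k$ whose coefficient in \eqref{gegen} is non-zero. They are linearly independent, and their span is $O(m)$-invariant. Since $\delta>0$, the span contains all harmonic polynomials of degree at most $k$. Unless $m/2-\delta$ is a positive integer, it consists of all polynomials of degree at most $k$. Hence $N\ge c_1k^{m'}$. With $y^*=y/|y|^2$, we get
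$$|sx-y|^{-2\delta}=|y|^{-2\delta}\sum_{\alpha=1}^Nb_\alpha s^{\deg P_\alpha}P_\alpha(x)P_\alpha(y^*)+O(s^{k+1})$$
uniformly for $|x|\le1$ and $y\in B$, where every $b_\alpha$ is non-zero.

The support of $\sigma$ contains $\Lambda_\Gamma$. The limit set contains $0$, and it meets the interior of $B$ because it is $\gamma$-invariant. By Lemma \ref{zariski}, the functions $P_\alpha(x)$ are linearly independent in $L^2(\sigma)$ on the unit ball, and so are the functions $|y|^{-2\delta}P_\beta(y^*)$ on $B$. Let $g_\beta$ be the dual basis of the latter family, inside its span. Let $\tilde f_\alpha$ be the dual basis of the family $P_\alpha(Q^jx)$ on the unit ball, again inside its span. We extend these functions by zero. They are bounded independently of $j$, because $O(m)$ is compact. Put $f_\alpha=\tilde f_\alpha\circ\gamma^{-j}$. By conformality and Lemma \ref{identify},
\begin{align*}
\Theta(f_\alpha\otimes g_\beta)&=cs^\delta\iint\tilde f_\alpha(x)g_\beta(y)\,|sQ^jx-y|^{-2\delta}d\sigma(x)d\sigma(y)\\
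&=cs^\delta\big(b_\alpha s^{\deg P_\alpha}1_{\alpha=\beta}+O(s^{k+1})\big).
\end{align*}
The diagonal terms are at least a constant times $s^{k+\delta}$ in absolute value, so they dominate the error for large $j$. Dividing all the functions by a constant depending on $k$, we obtain the lemma.
\end{proof}

\begin{lem}\label{upper}
Let $p>\max\{d,\delta_\Gamma\}$. Then the numbers $N$ of Lemma \ref{lower} satisfy $N\le Ck^{p-1}\log k$ for all large $k$.
\end{lem}
\begin{proof}
Using the Euclidean norm of the upper half space, define
$$h(x)=\min\{0,\ \max\{\log|F(x)|,\ \log2s\}\}.$$
The hyperbolic gradient of $\log|z|$ has norm $1/\cosh D$, where $D$ is the distance from $z$ to the axis of $\gamma$. In particular $h$ is Lipschitz, uniformly in $j$. If $2s\le|z|\le1$, then the point of the axis nearest to $z$ lies within distance $\ell$ of $\gamma^io$ for some $0\le i\le j$. Thus, by equivariance and \eqref{int},
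$$\int_X|\nabla h|^p\le C\sum_{i=0}^j\int_Xe^{-p\,d_\H(F(x),\gamma^io)}dx\le C\log(1/s).$$

We apply Proposition \ref{factor} to $A_j$ and $B$ with $\epsilon=c_2s$. The change of coordinates between the two models is smooth near $0$ and near $B$. Hence, if $c_2$ is a small constant and $j$ is large, we have $|F|\le2s$ on $U(A_j,2\epsilon)$ and $|F|\ge1$ on $U(B,2\epsilon)$. On these sets $h$ equals $\log2s$ and $0$ respectively. For every $\tau$ it follows that
$$\Theta(f_\alpha\otimes g_\beta)=(2s)^\tau\langle e^{\tau h}Ge^{-\tau h}\varphi_{f_\alpha},\psi_{g_\beta}\rangle+O(s^\infty).$$
Take $\tau=2k$ with $k\ge2$. Proposition \ref{weyl} and the bounds on $\varphi_{f_\alpha}$ and $\psi_{g_\beta}$ give
$$a_N(\mathsf M_j)\le C_k\,s^{\,2k-8n-C_*k^p(\log k)/N}+O(s^\infty).$$
Here $C_*$ is independent of both $j$ and $k$, and the other constants are independent of $j$. We compare this with Lemma \ref{lower} and let $j\to\infty$ with $k$ fixed. We obtain
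$$k+\delta\ge2k-8n-C_*k^p(\log k)/N,$$
which proves the lemma.
\end{proof}

Letting $k\to\infty$ in Lemmas \ref{lower} and \ref{upper}, we get $m'\le p-1$ for every $p>\max\{d,\delta_\Gamma\}$. That is,
$$m'+1\le\max\{d,\delta_\Gamma\}.$$
If $m'=m$, the left hand side is $n$, whereas $d<n$ and $\delta_\Gamma\le n-1$. This is impossible, so $m/2-\delta$ is a positive integer and $m\le\max\{d,\delta_\Gamma\}$. By \eqref{delta} we then have $\delta_\Gamma\le\delta<m/2$. Hence $m\le d$, which means that $n=d+1$ and $m=d$. This completes the proof of Theorem \ref{thm:main}.

\begin{proof}[Proof of Corollary \ref{cor}]
Passing to a subgroup of finite index, we may assume that $\pi$ is torsion-free, and take $M=\H^d/\pi$. Let $\omega_x$ be the visual probability measure on $S^{d-1}$ seen from $x$. We shall show that $k_*\omega_x$ is the harmonic measure of $\rho$.

The action of $\pi$ is ergodic for $\omega_x\times\omega_x$, and $\rho(\pi)$ has no fixed point. Hence the set of pairs with $k(\xi)=k(\eta)$ is null, and $k_*\omega_x$ has no atom. Let $W_t$ now be the Brownian motion on $\H^d$, with limit $W_\infty\in S^{d-1}$. By martingale convergence, $k_*\omega_{W_t}$ almost surely converges weakly to the Dirac mass at $k(W_\infty)$. On the other hand, write $W_t=g_tx_t$ with $g_t\in\pi$ and with $x_t$ in a fixed compact set. Then
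$$k_*\omega_{W_t}=\rho(g_t)_*k_*\omega_{x_t},\qquad k_*\omega_{x_t}\le Ck_*\omega_x,\qquad\rho(g_t)o\to Z.$$
By the convergence property, the same measures converge to the Dirac mass at $Z$. Therefore $k(W_\infty)=Z$ almost surely, as claimed.

By Theorem \ref{thm:main}, the measure $k_*\omega_x$ is carried by a $\sigma$-null Borel set. Its preimage under $k$ is the required set.
\end{proof}

Finally we show that the exception in Theorem \ref{thm:main} cannot be dropped. The metric below is the one constructed by Nayatani \cite{Nay}, and the role of the exponent $d/2-1$ in conformally flat geometry was found by Schoen and Yau \cite{SY}.

\begin{prop}\label{example}
For every $d\ge3$ there are a closed Riemannian $d$-manifold $M$ and a representation of $\pi_1(M)$ onto a discrete, Zariski dense subgroup of $\Isom(\H^{d+1})$ whose harmonic measure is equivalent to a conformal measure of dimension $d/2-1$.
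\end{prop}
\begin{proof}
We first find a Zariski dense Schottky group with critical exponent $d/2-1$. For small $\theta_0>0$, take a maximal symmetric $3\theta_0$-separated set $\{\pm v_1,\dots,\pm v_q\}$ in $S^d$, so that $q\ge c\theta_0^{-d}$. For $0<\theta\le\theta_0$, consider the hyperbolic translations of length $2\log\cot(\theta/2)$ along the diameters through the $v_i$. They pair the disjoint caps of radius $\theta$ about the points $\pm v_i$, and so generate a Schottky group $\Gamma_\theta$. Its limit set meets every cap, and hence lies in no proper round subsphere. This implies Zariski density \cite{CG}. Counting words, we get
$$\delta_{\Gamma_{\theta_0}}\ge\frac{\log(2q-1)}{2\log\cot(\theta_0/2)}>\frac d2-1$$
if $\theta_0$ is small. As $\theta\to0$, the distances between the hyperplanes bounding the caps tend to infinity, so $\delta_{\Gamma_\theta}\to0$. The critical exponent varies continuously in an analytic family of convex cocompact groups \cite{BCLS}. Thus some $\Gamma=\Gamma_\theta$ has $\delta_\Gamma=d/2-1$.

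Let $\sigma$ be the Patterson-Sullivan measure of $\Gamma$, a conformal measure of dimension $\delta_\Gamma$ supported on $\Lambda_\Gamma$ \cite{Sul79}. The set $X=S^d\setminus\Lambda_\Gamma$ is connected, and $M=X/\Gamma$ is a closed manifold. For a continuous function $f$ on $S^d$, put
$$v_f(x)=\int f(\xi)\,|x-\xi|^{2-d}d\sigma(\xi).$$
These functions are annihilated on $X$ by the conformal Laplacian of the round metric $g_0$. Moreover $v_1(\gamma x)=|\gamma'(x)|^{1-d/2}v_1(x)$ for $\gamma\in\Gamma$. Hence the metric $v_1^{4/(d-2)}g_0$ descends to $M$. It is scalar flat, and $v_f/v_1$ is a bounded harmonic function for it.

By cocompactness and the transformation rule, $v_1(x)\to\infty$ as $x$ approaches $\Lambda_\Gamma$. Consequently $v_f(x)/v_1(x)\to f(\xi)$ as $x\to\xi\in\Lambda_\Gamma$. By the convergence property, the Brownian path $W_t$ itself converges in $S^d$ to $Z$. It follows that $\E_xf(Z)=v_f(x)/v_1(x)$, so that $d\nu_x=v_1(x)^{-1}|x-\xi|^{2-d}d\sigma(\xi)$.
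\end{proof}

\end{document}
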